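\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\begin{document}

\renewcommand{\smallskip}{\vspace{.1in}}
\newcommand{\Mor}{{\rm Mor}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\Proj}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\bfz}{{\mathbf z}}
\newcommand{\dbar}{\bar\partial}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\title[The Higher Rational Connectivity of Complete Intersections]{The Higher Rational Connectivity of Real and Complex Complete Intersections}
\author{Claude}
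\date{Autonomous unpublished manuscript}

\begin{abstract}
A very general complete intersection of degrees $d_1,\ldots,d_k$ in $\Proj^n$ is rationally connected to order $r$ as soon as $\sum d_i^{r+1}\le n$: its $r$-fold iterated spaces of rational curves are rationally connected. For a smooth real complete intersection of large enough dimension, every continuous map from an $r$-dimensional compact real algebraic set to the punctured cone is a limit of regular maps. Consequently the double cover of the real locus is $r$-connected exactly when the punctured cone is rationally $r$-connected over the reals.
\end{abstract}
\maketitle

Rational curves play the part of paths in algebraic geometry, and rationally connected varieties \cite{KMM} correspond to path-connected spaces. In topology, connectedness is the first of an infinite sequence of conditions, each obtained by imposing the preceding one on spaces of paths. Hypersurfaces suggest that there is such a sequence in algebraic geometry too. A smooth hypersurface of degree $d$ in $\Proj^n$ is rationally connected exactly when $d\le n$. For a general hypersurface with $d^2+d+1\le n$, Harris and Starr \cite{HS} showed that the spaces of rational curves are again rationally connected. By work of Starr and de Jong \cite{Sta,dJS}, the same holds for the curves through two general points as soon as $d^2\le n$. Thus one meets the first two of the inequalities
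\[d^{r+1}\le n,\qquad r=0,1,2,\ldots\]
of the Tsen--Lang theorem. In this paper we show that the pattern continues for all $r$, and we relate higher rational connectivity to the topology of real points.

Such a relation was proposed by Larsen and Lindenstrauss \cite{LL}. They proved that the non-singular locus of an intersection of real quadrics has a highly connected double cover if all non-zero forms in the linear system have large Witt index, by contracting spheres along chains of real lines. They suggested that strong enough rational connectedness should always force a real variety to be highly connected, and pointed out that even a definition of higher rational connectedness was lacking. We prove a precise form of their principle, together with its converse, for all smooth complete intersections whose dimension is large compared with their degrees.

Let $F=(F_1,\ldots,F_k)$ be a system of forms of degrees $d_i\ge2$ on $V=\C^{n+1}$. It defines a scheme $X\subset\Proj^n$ with affine cone $Y\subset V$. We write $Y^{ns}$ for the set of points of $Y$ at which the $dF_i$ are independent, so that $Y^{ns}=Y\setminus\{0\}$ when $X$ is a smooth complete intersection. If $L$ is a line bundle on a projective variety $T$, then $\Mor_L(T,X)$ is the scheme of morphisms $T\to X$ under which ${\mathcal O}(1)$ pulls back to $L$. An irreducible variety is called rationally connected if its smooth projective models are. Our first result is the following.

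\begin{theorem}
\label{ComplexThm}
Let $T$ be a product of projective spaces of total dimension $r$, let $L$ be any ample line bundle on $T$, and let $X$ be a smooth complete intersection. Assume one of the following:
\begin{enumerate}
\item[(a)] $\sum d_i^{r+1}\le n$, and $X$ is general;
\item[(b)] the degrees $d_i$ are equal, and $2\cdot3^r\sum d_i^{r+1}\le n$;
\item[(c)] $n$ is sufficiently large in terms of $r$ and $d_1,\ldots,d_k$ alone.
\end{enumerate}
Then $\Mor_L(T,X)$ is an irreducible, rationally connected variety with canonical singularities, of dimension $(n+1)h^0(L)-\sum h^0(L^{d_i})-1$.

If moreover $T=T'\times\Proj^1$ and $L=L'\boxtimes{\mathcal O}(e)$ with $e\ge2$, then the restriction to $T'\times\{0,\infty\}$,
\[\Mor_L(T,X)\to\Mor_{L'}(T',X)\times\Mor_{L'}(T',X),\]
is dominant, and its general fiber is irreducible and rationally connected.
\end{theorem}

For $T=(\Proj^1)^r$ we obtain the space of rational curves on the space of rational curves, and so on $r$ times. The theorem says that at every stage the curves joining two general points form a rationally connected variety. This is the sense in which $X$ is rationally connected to order $r$. The open set in (a) may depend on $(T,L)$, so a very general $X$ serves for all of them at once.

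The inequality in (a) is close to the limit of what is true. For a quadric with $n=2^{r+1}-3$ and $r\ge2$, the maps into one maximal linear subspace already exceed the stated dimension when $L$ is a high power. For any degrees with $\sum d_i^{r+1}>n+1$, the adjunction formula predicts an ample canonical class for the natural compactification of $\Mor_L(T,X)$ when $L$ is a high power, although we do not prove that rational connectedness fails there.

For $T=\Proj^r$ and $X$ a smooth hypersurface, irreducibility and the dimension formula were proved by Browning and Yamagishi \cite{BY} for $r=2$ and by Mishra \cite{Mis} for larger $r$, under bounds on $n$ which grow with $L$. The latter paper also reports forthcoming work of Hase-Liu on these two questions for arbitrary sources. The point of Theorem~\ref{ComplexThm} is the rational connectedness, for $r\ge 2$ and all $L$.

\smallskip

Now suppose that $F$ is real and $X$ is a smooth complete intersection. Then $Y^{ns}(\R)$ is homotopy equivalent to the double cover of $X(\R)$ in $S^n$. A map from a real algebraic set is \emph{regular} if its coordinates are quotients of polynomials whose denominators have no zeros on that set.

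\begin{theorem}
\label{RealThm}
Let $X$ be a smooth real complete intersection with
\[n\ge k+5\sum_i(2d_i+1)^{2r+1},\]
and let $B$ be any compact real algebraic set of dimension at most $r$. Then every continuous map $B\to Y^{ns}(\R)$ is a uniform limit of regular maps. In particular, so is every continuous map $B\to X(\R)$ which lifts to the double cover.
\end{theorem}

Rational connectedness asks that a dense set of pairs of points lie on rational curves. Over $\R$, a pair of points is a map from $S^0$ and a rational curve is a regular map from $S^1$, so there is an evident way to continue.

\begin{definition}
The real locus $M$ of a real variety is \emph{rationally $r$-connected} if it is non-empty and, for $0\le j\le r$, every regular map $S^j\to M$ is a uniform limit of restrictions to the equator of regular maps $S^{j+1}\to M$.
\end{definition}

\begin{corollary}
\label{IntroCor}
Let $X$ be a smooth real complete intersection with $n\ge k+5\sum(2d_i+1)^{r+2}$. The double cover of $X(\R)$ is $r$-connected if and only if $Y^{ns}(\R)$ is rationally $r$-connected.
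\end{corollary}

Both statements follow from Theorem~\ref{MainTheorem} below, which allows singular varieties. No hypothesis resembling a large Witt index is made. The real locus may have homotopy in low degrees, and it may contain no line at all, as happens for $x_1^4+\cdots+x_n^4=x_0^4$.

For sources of dimension one, approximation theorems were proved by Bochnak and Kucharz \cite{BK1} for rational targets, by Benoist and Wittenberg \cite{BW} for several further classes, and recently by Wu \cite{W} for all rationally connected targets. In higher dimension, the general theorems known to us \cite{BK2,Ba} need targets with algebraic sprays, such as homogeneous or retract rational varieties, and they apply to maps already known to be homotopic to regular ones. Hypersurfaces of large degree are not known to be of this kind in any dimension. Theorem~\ref{RealThm} also produces a regular map in every homotopy class.

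\smallskip

The idea of the proof of Theorem~\ref{ComplexThm} is to degenerate $T$ to a union of linear spaces, in the manner familiar for toric varieties \cite[Ch.~14]{Stu}. A map to $X$ then becomes a triangulated polyhedron whose simplices are linear subspaces of $X$, a higher-dimensional version of the chains of lines in \cite{LL}. Each vertex enters a number of equations which is bounded independently of $L$. We show that the cone of such polyhedra has rational singularities, and deduce that the mapping spaces have Fano compactifications with canonical singularities. The balanced decompositions which describe the degeneration also appear in \cite{Mis}. In case (b) we count jets over finite fields, as Glas and Hase-Liu \cite{GH} did for curves.

For Theorem~\ref{RealThm}, we place near each value $u(b)$ of the given map a small, highly flexible real torus $\phi_b\colon(\Proj^1)^s\to X$. Its circles come from smoothing pairs of conjugate lines, a device taken from Koll\'ar \cite{Ko}. As in \cite{LL}, continuity in $b$ is obtained by lifting through submersions with highly connected fibers. We then consider
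\[b\mapsto\phi_b(\theta_N(b)),\]
where $\theta_N$ is a Latt\`es map of large degree. On real points this stays near $u$. On complex points, $\theta_N$ varies so much faster than $\phi_b$ that the map is almost holomorphic, and Newton's method makes it algebraic. This step is in the spirit of Donaldson \cite{D} and Gournay \cite{Go}.

\smallskip

We begin with two notions which are used in both proofs. The first goes back to Birch \cite{Bi}.

\begin{definition}
The system $F$ has \emph{rank at least $m$} if, for every non-trivial complex linear combination $G$ of forms $F_i$ having a common degree, the critical locus $\{dG=0\}$ has codimension at least $m$ in $V$.
\end{definition}

A smooth complete intersection has rank at least $n+2-k$. Indeed, $G$ vanishes on its critical locus, so $k-1$ of the $F_i$ cut that cone down to a subset of $Y\setminus Y^{ns}=\{0\}$. We will often use the fact that the codimension of a closed cone is at least the codimension, inside any linear subspace, of its intersection with that subspace.

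\begin{definition}
Let $A=\bigoplus A_j$ be a commutative graded $\C$-algebra generated by the finite-dimensional space $A_1$. An element $g\in V\otimes A_1$ is \emph{free} if the linear map
\[dF_g\colon V\to\bigoplus_iA_{d_i-1},\qquad h\mapsto\Bigl(\sum_jh_j\frac{\partial F_i}{\partial x_j}(g)\Bigr)_i\]
is surjective. We write $\cM(A)$ for the set of free $g$ with $F(g)=0$.
\end{definition}

Since $A_1A_{d_i-1}=A_{d_i}$, the map $F\colon V\otimes A_1\to\bigoplus A_{d_i}$ is a submersion at every free element. In particular, $\cM(A)$ is smooth.

\begin{lemma}
\label{FreeLemma}
If $F$ has rank at least $m$, the elements of $V\otimes A_1$ which are not free form a closed cone of codimension greater than $m-\sum\dim A_{d_i-1}$.
\end{lemma}

\begin{proof}
The set is clearly a closed cone. An element $g$ belongs to it if and only if some non-zero $\lambda=(\lambda_i)\in\bigoplus A_{d_i-1}^*$ annihilates $dF_g(V)$. Since $\lambda$ matters only up to scalars, it suffices to show that for fixed $\lambda$ these equations in $g$ define a set of codimension at least $m$.

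Let $d$ be the largest $d_i$ with $\lambda_i\ne0$. The dimension of our set is at most that of the cone defined by the parts of degree $d-1$ of the equations. The space $A_{d-1}$ is spanned by powers of elements of $A_1$, so for some $\alpha\in A_1$ the combination
\[G=\sum_{d_i=d}\lambda_i(\alpha^{d-1})F_i\]
is non-trivial. The cone meets $V\otimes\alpha\cong V$ in the critical locus of $G$, so it has codimension at least $m$.
\end{proof}

\begin{definition}
A system of $l$ forms of positive degrees is \emph{mild} if its affine zero scheme has codimension $l$ and has rational singularities (and so, in particular, is normal).
\end{definition}

\begin{lemma}
\label{MildLemma}
The following statements hold over $\C$.
\begin{enumerate}
\item Among systems of forms of given degrees, the mild ones form a Zariski-open set.
\item A system of forms is mild if, for some assignment of rational weights to the variables, its parts of lowest weight form a mild system. It is also mild if its restriction to a linear subspace is mild.
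\item A mild system defines an irreducible cone. Its projectivization, if non-empty, has canonical singularities and is rationally connected.
\item If the parts of highest degree of a system of polynomials form a mild system, the polynomials define an irreducible, rationally connected variety.
\end{enumerate}
\end{lemma}

\begin{proof}
The universal zero scheme is flat over the space of systems near the vertex of a mild fiber. In a flat family, the set of points which are rational singularities of their fibers is open \cite[Th.~4]{E}. Nearby fibers therefore have the right dimension and rational singularities near their vertices, hence everywhere. This proves (1).

Weights define a one-parameter group of coordinate changes under which the forms, suitably rescaled, tend to their parts of lowest weight. So the first half of (2) follows from (1). The second half is the case of weights $0$ and $1$.

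A normal cone is connected, hence irreducible. If a homogeneous complete intersection of positive dimension has a rational singularity at its vertex, the sum of the degrees is less than the number of variables \cite{Fl}. The projectivization thus has ample anticanonical class. Its singularities are rational and Gorenstein, hence canonical, and a Fano variety with canonical singularities is rationally connected \cite{Z}. This proves (3).

For (4), homogenize the system with a new variable. The result is mild by (2), and the new variable does not vanish identically on its zero scheme, by dimension. Now apply (3).
\end{proof}

\begin{lemma}
\label{ProductLemma}
Let $R$ be a finitely generated domain over $\C$ with rational singularities, and let $0\ne H\in R$. Then
\[R'=R[y_1,\ldots,y_d]/(y_1\cdots y_d+H)\]
is a domain with rational singularities. It is a free $R$-module on the monomials in the $y_j$ which are not divisible by $y_1\cdots y_d$.
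\end{lemma}

\begin{proof}
The last statement follows by division with remainder. It shows that $R'$ embeds in $R'[1/H]$, which is a Laurent polynomial ring over $R[1/H]$, so $R'$ is a domain.

Choose a resolution $\pi\colon U\to{\rm Spec}\,R$ on which the divisor of $H$ has normal crossings, and let $\pi'\colon U'\to{\rm Spec}\,R'$ be its base change, which is proper and birational. In local analytic coordinates, $U'$ is a toric hypersurface
\[y_1\cdots y_d=u_1^{a_1}\cdots u_l^{a_l}.\]
At a singular point, two of the $y_j$ and one of the $u_j$ must vanish, so the hypersurface is regular in codimension one and hence normal. Normal toric varieties have rational singularities. By flat base change $R\pi'_*{\mathcal O}_{U'}={\mathcal O}$, so $R'$ has rational singularities as well.
\end{proof}

We next write down the equations for maps from $T$. Taking partial sums of exponents, we index the monomials of degree $e$ on $\Proj^l$ by the integer vectors with $0\le v_1\le\cdots\le v_l\le e$. Doing this for each factor of $T$, we index the monomial basis $\{t^v\}$ of $H^0(L^d)$ by a set $P_d\subset\Z^r$, in such a way that $t^vt^w=t^{v+w}$. Put $P=P_1$. For $g=\sum_{v\in P}g(v)t^v$ with $g(v)\in V$ we have
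\[F_i(g)=\sum_{a\in P_{d}}\Phi_{i,a}t^a,\qquad
\Phi_{i,a}=\sum_{v^1+\cdots+v^d=a}\tilde F_i(g(v^1),\ldots,g(v^d)),\]
where $d=d_i$ and $\tilde F_i$ is the symmetric multilinear form belonging to $F_i$. Let $Q$ be the cone defined by all the $\Phi_{i,a}$. Then $\Mor_L(T,X)$ is the open subscheme of $\Proj Q$ on which $g$ has no zero on $T$.

The \emph{balanced decomposition} of $a\in P_d$ is $a=a^1+\cdots+a^d$, where
\[a^j_\iota=\Bigl\lfloor\frac{a_\iota+j-1}{d}\Bigr\rfloor,\qquad1\le j\le d,\quad1\le\iota\le r.\]
The vectors $a^j$ lie in $P$, and they form a non-decreasing sequence in the cube $a^1+\{0,1\}^r$. Let $\Psi_{i,a}$ be the sum of those terms of $\Phi_{i,a}$ for which $(v^j)$ is a rearrangement of $(a^j)$. It is a multinomial coefficient times $\tilde F_i(g(a^1),\ldots,g(a^d))$. We call $\Psi=(\Psi_{i,a})$ the \emph{balanced system} of $(F,T,L)$.

\begin{lemma}
\label{BalancedLemma}
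Give each coordinate of $g(v)$ the weight
\[\sum_\iota v_\iota^2+\sum_{\iota<\kappa}(v_\iota-v_\kappa)^2.\]
Then $\Psi_{i,a}$ is the part of lowest weight of $\Phi_{i,a}$.
\end{lemma}

\begin{proof}
Integers with a given sum have the least possible sum of squares exactly when any two of them differ by at most $1$. The balanced decomposition achieves this for all the linear forms $v_\iota$ and $v_\iota-v_\kappa$ at once, so any decomposition $(v^j)$ of least weight does too. The entries of each difference $v^j-v^{j'}$ then lie all in $\{0,1\}$ or all in $\{0,-1\}$. We may therefore reorder the $v^j$ so that every coordinate is non-decreasing in $j$, and this forces $v^j=a^j$.
\end{proof}

\begin{proposition}
\label{ReductionProp}
Suppose that $\sum d_i^{r+1}\le n$ and that the balanced system of $(F,T,L)$ is mild. Then the first conclusion of Theorem~\ref{ComplexThm} holds. If the balanced system of $(F,T',L')$ is also mild, so does the second.
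\end{proposition}

\begin{proof}
We first check that $\Mor_L(T,X)$ is non-empty. To enlarge a $(j-1)$-plane in $X$ to a $j$-plane, one must solve $\sum\binom{d_i+j-1}{j}\le\sum d_i^j$ homogeneous equations on a complementary subspace of dimension $n+1-j$. This is possible for $j\le r$, because $n\ge\sum d_i^r+2^r$. So $X$ contains an $r$-plane, and $r+1$ general sections of $L$ give a morphism from $T$ to this plane. By Lemmas~\ref{BalancedLemma} and~\ref{MildLemma}, the system $\Phi$ is mild, and the first conclusion follows.

Now let $T=T'\times\Proj^1$, with $v_r\in\{0,\ldots,e\}$ the coordinate belonging to the last factor. Let $Q'$ be the cone attached to $(T',L')$, which is also defined by a mild system. The equations with $a_r=0$ or $a_r=d_ie$ involve only the $g(v)$ with $v_r=0$ or $v_r=e$, and they define $Q'\times Q'$. Call all other equations and variables \emph{interior}.

Replace each interior equation $\Phi_{i,a}$ by its part $\Phi^+_{i,a}$ of highest degree in the interior variables. The function on $\{0,\ldots,e\}$ which is $0$ at the ends and $1$ elsewhere is concave, so this highest degree is attained by the balanced decomposition. It is positive because $e\ge2$. The new system therefore still has $\Psi$ as its part of lowest weight, so it is mild. Its zero scheme $Q^+$ maps onto $Q'\times Q'$, as one sees by setting the interior variables equal to zero.

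Both $Q^+$ and $Q'\times Q'$ are irreducible of the expected dimension, so a general fiber has the expected dimension. It also has rational singularities, by generic smoothness and generic base change applied to a resolution of $Q^+$. Thus, over a general point $(g_0,g_\infty)\in Q'\times Q'$, the $\Phi^+_{i,a}$ form a mild system in the interior variables. By Lemma~\ref{MildLemma}(4), the fiber of $Q\to Q'\times Q'$ over this point is irreducible and rationally connected.

Since $Q$ is irreducible, a dense open subset $U$ of this general fiber consists of sections without zeros on $T$. So the restriction map in the theorem is dominant. Rescaling the coordinate on $\Proj^1$ gives a surjection from $\C^\times\times U$ to its fiber over $([g_0],[g_\infty])$, which is therefore irreducible and rationally connected.
\end{proof}

It remains to find mild balanced systems. The next proposition is the source of the exact bound in Theorem~\ref{ComplexThm}(a).

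\begin{proposition}
\label{ModelProp}
Consider the following forms in $1+\sum d_i^{r+1}$ variables:
\[F_i=z^{d_i}+\sum_{c\in\{0,\ldots,d_i-1\}^r}\ \prod_{j=1}^{d_i}x_{i,c,j},\qquad1\le i\le k.\]
Their balanced system is mild for every $(T,L)$ with $\dim T=r$.
\end{proposition}

\begin{proof}
The unknowns are $z(v)$ and $x_{i,c,j}(v)$ for $v\in P$. Fix $i$ for the moment and omit it from the notation. Let $\supp\,c=\{\iota\mid c_\iota\ne0\}$. Give $z(v)$ weight $0$, and give $x_{c,j}(v)$ the weight
\[\sum_{\iota\in\supp\,c}\Bigl(\frac1d+\beta_{c,j,\iota}v_\iota\Bigr),\qquad
\beta_{c,j,\iota}=\begin{cases}1/(d-c_\iota)&j\le d-c_\iota,\\-1/c_\iota&j>d-c_\iota.\end{cases}\]
The form $\Psi_a$ is the sum of a positive multiple of $\prod_jz(a^j)$, which has weight $0$, and of the monomials $\prod_jx_{c,j}(v^j)$, where $c$ is arbitrary and $(v^j)$ is a rearrangement of $(a^j)$. Such a monomial has weight
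\[\sum_{\iota\in\supp\,c}\Bigl(1+\frac1{d-c_\iota}\sum_{j\le d-c_\iota}v^j_\iota-\frac1{c_\iota}\sum_{j>d-c_\iota}v^j_\iota\Bigr).\]
For fixed $\iota$, the integers $v^j_\iota$ differ by at most $1$, so each summand is non-negative. The summand vanishes exactly when each of the last $c_\iota$ of these integers exceeds each of the first $d-c_\iota$ by $1$. This means that $a_\iota\equiv c_\iota\pmod d$ and $v^j_\iota=a^j_\iota$ for all $j$.

Let $\bar a\in\{0,\ldots,d-1\}^r$ be the residue of $a$. We have shown that in a monomial of weight $0$, the vector $c$ agrees with $\bar a$ on $\supp\,c$. So either $\supp\,c$ is strictly contained in $\supp\,\bar a$, or $c=\bar a$. In the second case $v^j=a^j$ for all $j$, since the coordinates of $a^j$ outside $\supp\,\bar a$ do not depend on $j$. Restoring $i$, we find that the part of lowest weight of $\Psi_{i,a}$ is
\begin{equation}
\label{Triangular}
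M_{i,a}+H_{i,a},\qquad M_{i,a}=\prod_jx_{i,\bar a,j}(a^j),
\end{equation}
where $H_{i,a}$ is a non-zero form involving only the $z(v)$ and the $x_{i,c,j}(v)$ with $|\supp\,c|<|\supp\,\bar a|$.

Distinct monomials $M_{i,a}$ have no variable in common, because $\bar a$, $j$ and $a^j$ determine $a$. Moreover, no monomial of $H_{i,a}$ is divisible by any $M_{i',a'}$. For otherwise $i'=i$, and the two monomials are equal, having the same degree. Adding up the arguments $v$ of their variables gives $a'=a$, which is excluded by the condition on supports.

Start with the polynomial ring in the variables which occur in no $M_{i,a}$. Take the pairs $(i,a)$ in order of increasing $|\supp\,\bar a|$, and at each step adjoin the variables of $M_{i,a}$ and set (\ref{Triangular}) equal to zero. By induction and Lemma~\ref{ProductLemma}, the ring constructed before a given step is a domain with rational singularities, and it has a $\C$-basis consisting of the monomials divisible by none of the earlier $M_{i',a'}$. Hence $H_{i,a}$ is a non-zero element of it, and the lemma applies again. Each step adds $d_i$ variables and raises the dimension by $d_i-1$. So the system (\ref{Triangular}) is mild, and so is $\Psi$ by Lemma~\ref{MildLemma}(2).
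\end{proof}

For arbitrary smooth $X$ we use two known theorems. By Musta\c t\u a \cite{Mu}, a complex variety which is locally a complete intersection has rational singularities if all its jet schemes are irreducible. By Katz \cite[Th.~4]{Ka}, if $G$ is a form of degree $d$ over $\F_q$, in characteristic greater than $d$, whose critical locus has codimension $\gamma$, and $\psi$ is a non-trivial additive character, then the average of $\psi(G)$ is $O(q^{-\gamma/2})$. The implied constant depends only on $d$ and the number of variables.

\begin{proposition}
\label{JetProp}
If all $F_i$ have degree $d$, and $F$ has rank at least $m$ with $m>2k(d-1)(3d)^r$, then the balanced system is mild for every $(T,L)$ with $\dim T=r$.
\end{proposition}

\begin{proof}
For $\ell\ge1$, let $J_\ell$ be the scheme of solutions of $\Psi=0$ in $\C[\epsilon]/(\epsilon^\ell)$. It suffices to show that every $J_\ell$ is irreducible of the expected dimension $\ell\delta$, where $\delta=(n+1)|P|-k|P_d|$. Indeed, the cases $\ell=1,2$ show that $\Psi$ defines an irreducible, generically smooth complete intersection, hence a variety, and Musta\c t\u a's theorem applies.

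Fix $\ell$. The hypothesis and the desired conclusion are constructible conditions on the coefficients of $F$, so we may assume that $F$ is defined over a finite field of characteristic greater than $d$. Every component of $J_\ell$ has dimension at least $\ell\delta$. By the Lang--Weil estimate, it is enough to show that $q^{-\ell\delta}|J_\ell(\F_q)|\to1$ as $\F_q$ runs through the extensions of this field. By orthogonality of characters, this quantity is the sum over $\lambda$ of the average over $g$ of $\psi(G_\lambda(g))$, where
\[G_\lambda(g)=\Res_{\epsilon=0}\sum_{i,a}\lambda_{i,a}\Psi_{i,a}(g),\qquad\lambda_{i,a}\in\epsilon^{-\ell}\F_q[\epsilon]/\F_q[\epsilon].\]
Here $G_\lambda$ is a form of degree $d$ in the coefficients of the $g(v)\in V[\epsilon]/(\epsilon^\ell)$. The term $\lambda=0$ contributes $1$.

For $w\in P$, let $o(w)$ be the largest order of pole of the $\lambda_{i,a}$ with $a^1=w$, and let $|o|=\sum_wo(w)$. At most $q^{kd^r|o|}$ choices of $\lambda$ give the same function $o$. We claim that the critical locus of $G_\lambda$ has codimension at least
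\begin{equation}
\label{CodimBound}
\frac{m|o|}{3^r(d-1)}.
\end{equation}
For $o\ne0$ this is greater than $2kd^r|o|$. There are only finitely many functions $o$, so the claim and Katz's estimate finish the proof.

To prove the claim, work over $\bar\F_q$. Choose a congruence class $U\subset P$ modulo $3\Z^r$ with $\sum_{w\in U}o(w)\ge3^{-r}|o|$, and choose general scalars $\alpha_v$. We restrict $G_\lambda$ to the linear subspace with coordinates $x_w\in V[\epsilon]/(\epsilon^\ell)$, $w\in U$, given by
\[g(v)=\begin{cases}\alpha_vx_w&v\in w+\{0,1\}^r,\ w\in U,\\0&\text{otherwise.}\end{cases}\]
Restriction cannot increase the codimension of the critical locus. No unit cube meets two of the cubes $w+\{0,1\}^r$, so the restriction is a sum of forms in separate variables,
\[\sum_{w\in U}\Res_{\epsilon=0}\sum_i\nu_{i,w}F_i(x_w).\]
Here $\nu_{i,w}$ is a sum of non-zero constant multiples of $\alpha_{a^1}\cdots\alpha_{a^d}\lambda_{i,a}$, taken over a set of $a$ which includes all those with $a^1=w$. Different $a$ give different monomials in the $\alpha_v$. Hence the largest order of pole $o'$ of $\nu_{1,w},\ldots,\nu_{k,w}$ is at least $o(w)$.

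Suppose $o'>0$, and write $\sum_i\nu_{i,w}F_i=\epsilon^{-o'}(G+\epsilon G')$, where $G$ is a non-trivial combination of the $F_i$ with constant coefficients. The critical points of the summand belonging to $w$ are the $x$ for which
\[dG_x+\epsilon\,dG'_x\equiv0\pmod{\epsilon^{o'}}.\]
Let $V_0\subset V$ be an $m$-dimensional subspace meeting $\{dG=0\}$ only at $0$. If $x\in V_0[\epsilon]$ vanishes to order exactly $j$, the left side vanishes to order exactly $(d-1)j$. So critical points with coefficients in $V_0$ vanish to order at least $o'/(d-1)$, and the critical locus of this summand has codimension at least $m\,o(w)/(d-1)$. Adding over $w\in U$ gives (\ref{CodimBound}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ComplexThm}]
By Proposition~\ref{ReductionProp}, we need only show that the balanced systems are mild. The numerical hypotheses for $T$ imply those for $T'$, so it suffices to treat $T$. In case (a), the system of Proposition~\ref{ModelProp} uses at most $n+1$ variables, and Lemma~\ref{MildLemma}(1) gives mildness for general $F$. In case (b), the rank is at least $n+2-k>2k(d-1)(3d)^r$, and Proposition~\ref{JetProp} applies.

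In case (c), let $A$ be the polynomial ring in $n_0=1+\sum d_i^{r+1}$ variables, and assume $n+2-k\ge\sum\dim A_{d_i-1}$. Then $n+1\ge n_0$, and $V\otimes A_1$ contains a free element by Lemma~\ref{FreeLemma}. So $g\mapsto F(g)$ is dominant. In other words, the restriction of $F$ along a general linear embedding $\C^{n_0}\to V$ is a general system of forms. Its balanced system is mild by case (a), and it is the restriction of the balanced system of $F$ to a linear subspace. Lemma~\ref{MildLemma}(2) completes the proof.
\end{proof}

\smallskip

We turn to real varieties. For the rest of the paper, $F$ has real coefficients, $s\ge1$ is fixed, and
\begin{equation}
\label{RankHyp}
F\text{ has rank at least }5D,\qquad D=\sum_i(2d_i+1)^s.
\end{equation}
Note that $D\ge2s+1$. For a real graded algebra $A$, we apply the earlier notation to its complexification, and write $\cM(A)(\R)$ for the real points.

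We need two facts from topology. The first is a lifting theorem: if a submersion of manifolds has non-empty $(s-1)$-connected fibers, then every continuous map from a compact polyhedron of dimension at most $s$ to the base has a continuous lift. This is a case of Michael's selection theorem \cite[Th.~1.2]{Mic}, because the local product structure of a submersion makes its fibers a lower semicontinuous, equi-locally contractible family of closed sets. The second fact provides such fibers.

\begin{lemma}
\label{ConnLemma}
Let $\Sigma$ be a closed algebraic cone of codimension at least $\mu$ in a complex vector space. Let $f_1,\ldots,f_l$, with $l\le\mu-2$, be forms of positive degrees whose differentials are independent at each common zero outside $\Sigma$. Then $\{f_1=\cdots=f_l=0\}\setminus\Sigma$ is $(\mu-l-2)$-connected.
\end{lemma}

\begin{proof}
Call this manifold $M$. A general linear subspace $\Lambda$ of dimension $\mu$ meets $\Sigma$ only at $0$ and is transverse to $M$. So $M\cap\Lambda$ is a punctured cone which is an isolated complete intersection singularity of dimension $\mu-l$, and it is $(\mu-l-2)$-connected by Hamm's theorem \cite{Ha}. By the Lefschetz theorem for general linear sections of smooth quasi-projective varieties \cite[II.5.1]{GM}, the pair $(\Proj M,\Proj(M\cap\Lambda))$ is $(\mu-l-1)$-connected. The same then holds for the pair of $\C^\times$-bundles $(M,M\cap\Lambda)$.
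\end{proof}

For $\epsilon\ge0$ put
\[C_\epsilon=\R[\rho,x,y]/(x^2+y^2-\epsilon^2\rho^2),\qquad\xi=x+\sqrt{-1}\,y.\]
This is the ring of a circle of radius $\epsilon$, which for $\epsilon=0$ becomes a pair of conjugate lines. Write $A\circ A'=\bigoplus A_j\otimes A'_j$ for the Segre product. Let $S^{(0)}=\R[\rho]$ and $S^{(j+1)}=S^{(j)}\circ C_1$, so that $S^{(j)}$ has dimension $(2d+1)^j$ in degree $d$. We write $\rho$ also for the product of the elements $\rho$ of the factors. A real element $g\in V\otimes S^{(j)}_1$ defines a regular map $g/\rho$ from the torus $(S^1)^j$ to $\R^{n+1}$.

\begin{proposition}
\label{TorusProp}
Let $B$ be a compact polyhedron of dimension at most $s$, let $u\colon B\to Y^{ns}(\R)$ be continuous, and let $\delta>0$. There is a continuous map $\phi\colon B\to\cM(S^{(s)})(\R)$ such that for each $b\in B$, all values of $\phi_b/\rho$ on $(S^1)^s$ lie within $\delta$ of $u(b)$.
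\end{proposition}

\begin{proof}
We have $\cM(S^{(0)})=Y^{ns}$, and we add one circle at a time. Let $A=S^{(j)}$ with $j<s$, and let $c\colon B\to\cM(A)(\R)$ be continuous. It suffices to show that $c\rho$ is a uniform limit of continuous maps $B\to\cM(A\circ C_1)(\R)$.

Let $W$ be the complex vector space $V\otimes A_1$, and define
\begin{align*}
\Sigma&=\{(\bc,\bfz,\bfz')\in W^3\mid\bc\rho+\bfz\xi+\bfz'\bar\xi\text{ is not free for }A\circ C_0\},\\
\Sigma'&=\{(\bc,\bfz)\in W^2\mid\bc\rho+\bfz\xi\text{ is not free for }A\circ\C[\rho,\xi]\}.
\end{align*}
Setting $\bar\xi=0$ shows that $\Sigma'\times W\subset\Sigma$. By Lemma~\ref{FreeLemma}, both sets have codimension greater than $4D$. Put $\mu=2D+s+1$. The set of $\bc$ for which one of the fibers $\Sigma_\bc$, $\Sigma'_\bc$ has codimension less than $\mu$ lies in a closed subvariety $\Gamma\subset W$ of codimension greater than $2D-s$. Since $\cM(A)$ has codimension at most $D$, the manifold $\cM(A)(\R)$ meets $\Gamma$ in a semialgebraic set of codimension greater than $D-s>s$. After an arbitrarily small perturbation, we may assume that $c$ takes values in $O=\cM(A)(\R)\setminus\Gamma$.

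For $\bc\in O$, let
\[E_\bc=\{\bfz\in W\mid F(\bc\rho+\bfz\xi)=0,\ (\bc,\bfz,\bar\bfz)\notin\Sigma\}.\]
As $F(\bc)=0$, the equations here come from the positive powers of $\xi$. They are at most $D$ forms of positive degrees in $\bfz$. Their derivative with respect to $\bfz$ is $h\mapsto\xi\,dF_{\bc\rho+\bfz\xi}(h)$, $h\in W$, and it is surjective when $\bfz\notin\Sigma'_\bc$. Hence the $E_\bc$ are the fibers of a submersion to $O$.

The set $\Sigma'_\bc$ is a cone, since rescaling $\xi$ is an automorphism of $\C[\rho,\xi]$. By Lemma~\ref{ConnLemma}, the solutions $\bfz$ outside $\Sigma'_\bc$ form a non-empty $(s-1)$-connected manifold, of real codimension at most $2D$ in $W$. To obtain $E_\bc$ we remove the $\bfz$ with $(\bfz,\bar\bfz)\in\Sigma_\bc$. The pairs $(\bfz,\bar\bfz)$ make up a real form of $W^2$, so these $\bfz$ form a real algebraic set of real codimension at least $\mu$ in $W$. It meets our manifold in codimension at least $s+1$. Thus $E_\bc$ is non-empty and $(s-1)$-connected, and the lifting theorem gives a continuous choice of $z(b)\in E_{c(b)}$. Since $\xi\bar\xi=0$ in $C_0$, we obtain a continuous map
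\[g_0=c\rho+z\xi+\bar z\bar\xi\colon B\to\cM(A\circ C_0)(\R).\]

Identify the parts of degree $d$ of all the $C_\epsilon$ by means of the basis consisting of the $\rho^{d-l}\xi^l$ and $\rho^{d-l}\bar\xi^l$. The real equations $F(g)=0$ over $A\circ C_\epsilon$ then depend polynomially on $\epsilon$, and for $\epsilon=0$ their derivative at each $g_0(b)$ is surjective. Apply the implicit function theorem in the directions orthogonal to its kernel. As $B$ is compact and freeness is an open condition, we get for small $\epsilon$ continuous maps $g_\epsilon\colon B\to\cM(A\circ C_\epsilon)(\R)$ which converge uniformly to $g_0$. For $\epsilon>0$, the substitution $(x,y)\mapsto(\epsilon x,\epsilon y)$ is an isomorphism $C_\epsilon\to C_1$. It turns the $g_\epsilon$ into maps to $\cM(A\circ C_1)(\R)$ which converge to $c\rho$.
\end{proof}

From now on, let $Z=(\Proj^1)^s$ and $L={\mathcal O}(2,\ldots,2)$. The usual parametrization of the circle identifies $S^{(s)}$ with $\bigoplus H^0(Z,L^j)$ and $(S^1)^s$ with $Z(\R)$. The section $\rho$ of $L$ has no real zeros.

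\begin{corollary}
\label{ExtensionCor}
Let $\Delta\subset Z$ be a closed subscheme defined over $\R$, let $u\colon\Delta(\R)\to Y^{ns}(\R)$ be continuous, and let $\delta>0$. There is a continuous map $\phi\colon Z(\C)\to V\otimes H^0(L)$, commuting with complex conjugation, such that
\begin{enumerate}
\item $\phi_b$ is free for all $b\in Z(\C)$;
\item $F(\phi_b)=0$ for all $b\in\Delta(\C)$;
\item $|\phi_b/\rho-u(b)|<\delta$ on $Z(\R)$, for all $b\in\Delta(\R)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma~\ref{FreeLemma}, the elements which are not free have codimension greater than $4D$. So the set of free elements and the set of real free elements are both $2s$-connected. By Lemma~\ref{ConnLemma}, $\cM(S^{(s)})$ is $(3D-2)$-connected, hence $2s$-connected as well.

Lifting a semialgebraic triangulation of the quotient by conjugation, we get a cell decomposition of $Z(\C)$ in which $\Delta(\C)$ and $Z(\R)$ are subcomplexes and the cells outside $Z(\R)$ come in conjugate pairs. Define $\phi$ on $\Delta(\R)$ by Proposition~\ref{TorusProp}. Extend it cell by cell, first over $\Delta(\C)$ with values in $\cM(S^{(s)})$, then over $Z(\R)$ with real free values, and finally over the rest of $Z(\C)$ with free values. On each conjugate pair, extend over one cell and use the conjugate map on the other.
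\end{proof}

Let $E=\C/\Z[\sqrt{-1}]$, and let $\wp\colon E\to\Proj^1$ be the Weierstrass function, which is the quotient by $\pm1$ and commutes with conjugation. The Latt\`es map $\theta_N\colon\Proj^1\to\Proj^1$ is the real rational function defined by
\[\theta_N(\wp(z))=\wp(Nz).\]
We let it act on every factor of $Z$, and put $L_N=\theta_N^*L$. A line bundle on $Z$ which does not depend on $N$ is given its Fubini--Study metric, its pullback by $\theta_N$ is given the pulled-back metric, and $\|\cdot\|$ denotes the supremum norm on $Z(\C)$. The next lemma contains all the analysis that we need.

\begin{lemma}
\label{LattesLemma}
The following statements hold for all large $N$.
\begin{enumerate}
\item Fix $j\ge1$, a line bundle $\cA$ on $Z$, and a continuous section $\alpha$ of $\cA$. There are numbers $\delta_N\to0$ such that for every $f\in H^0(L_N^j)$, some $f'\in H^0(\cA\otimes L_N^j)$ satisfies $\|f'-\alpha f\|\le\delta_N\|f\|$.
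\item Fix $d\ge2$, and let $\tau$ run through the monomial basis of $H^0(L^{d-1})$. Every $f\in H^0(L_N^d)$ can be written as $\sum_\tau(\theta_N^*\tau)f_\tau$ with $f_\tau\in H^0(L_N)$ and $\|f_\tau\|\le C\|f\|$, where $C$ is independent of $N$ and $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first recall a standard estimate. Let $\cB$ be a line bundle of degree $\nu>0$ on $E$, with a metric of translation-invariant curvature. Its pullback to $\C$ can be trivialized so that the norm of a section $\beta$ at $z$ is $|\beta(z)|e^{-\pi\nu|z|^2/2}$. For a smooth section $\beta$ of $\cB$, put
\[K\beta(z)=\frac1\pi\int_\C\frac{e^{\pi\nu(z-\zeta)\bar\zeta}}{z-\zeta}\,\beta(\zeta)\,d{\rm Area}(\zeta).\]
Measured in the metric, the kernel has size $e^{-\pi\nu|z-\zeta|^2/2}/\pi|z-\zeta|$, so $\|K\beta\|\le\sqrt{2/\nu}\,\|\beta\|$. The exponential factor is holomorphic in $z$ and equals $1$ on the diagonal, so $\partial(K\beta)/\partial\bar z=\beta$. Up to scalars, the isometric lifts of translations are
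\[\beta(z)\mapsto e^{-\pi\nu(z\bar a+|a|^2/2)}\beta(z+a),\]
and a change of variable shows that $K$ commutes with them. Hence $K\beta$ is again a section of $\cB$ on $E$.

Suppose first that $s=1$. For a fixed $\cA$ and a fixed $l\ge1$, consider
\[\cB=\wp^*(\cA\otimes\theta_N^*{\mathcal O}(l))=\wp^*\cA\otimes[N]^*\wp^*{\mathcal O}(l).\]
Its degree is at least $N^2$ for large $N$. Its metric is within a factor independent of $N$ of a metric with invariant curvature, because this is true of $\wp^*\cA$ and $\wp^*{\mathcal O}(l)$ and is preserved by $[N]^*$. So the $\dbar$-equation in $\cB$ is solved by a linear operator of norm $O(1/N)$. A holomorphic section of $\cB$ descends to $\Proj^1$ after averaging under $\pm1$.

To prove (1) for smooth $\alpha$, pull back to $E$, solve $\dbar w=f\dbar\alpha$, and let $f'$ be the average of $\alpha f-w$. Then $\|f'-\alpha f\|=O(1/N)\|f\|$.

For (2), let $\sigma_0,\sigma_1$ be the pullbacks of the homogeneous coordinates by $\wp\circ[N]$, and put $\eta_i=\bar\sigma_i/(\sigma_0\bar\sigma_0+\sigma_1\bar\sigma_1)$. These sections of the dual bundle are pullbacks by $[N]$ of fixed smooth sections, so they are bounded, and
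\[\omega=\eta_1\dbar\eta_0-\eta_0\dbar\eta_1\]
has norm $O(N)$. From $\sigma_0\eta_0+\sigma_1\eta_1=1$ we get $\sigma_1\omega=\dbar\eta_0$ and $\sigma_0\omega=-\dbar\eta_1$. Given a holomorphic section $f$ of $\theta_N^*{\mathcal O}(l+2)$ with $l\ge1$, solve $\dbar w=f\omega$ with $\|w\|=O(\|f\|)$. Then
\[f_0=f\eta_0-\sigma_1w,\qquad f_1=f\eta_1+\sigma_0w\]
are holomorphic, have norm $O(\|f\|)$, and satisfy $f=\sigma_0f_0+\sigma_1f_1$. Averaging preserves these properties. Applying this for $l=2d-2,\ldots,1$ proves (2).

In both constructions the result depends linearly on $f$. For general $s$, the spaces of holomorphic sections are tensor products, so we can apply the operators in one variable after another. The estimates persist, since they hold with the other variables fixed. This proves (2), and it proves (1) when $\alpha$ is a finite sum of products of smooth sections pulled back from the factors. Such sums are uniformly dense among continuous sections, so (1) holds in general.
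\end{proof}

We are now ready to prove the general form of the real theorem.

\begin{theorem}
\label{MainTheorem}
Let $F$ be a system of real forms of degrees $d_i\ge2$ and of rank at least $5\sum(2d_i+1)^s$. Let $B\subset\R^s$ be a compact real algebraic set. Then every continuous map $u\colon B\to Y^{ns}(\R)$ is a uniform limit of regular maps $B\to Y^{ns}(\R)$.
\end{theorem}

\begin{proof}
We may assume that $B$ is non-empty. Write it as the real zero set of a single polynomial, and homogenize this polynomial in each variable. We get a real section $p$ of a line bundle $\cA$ on $Z$. Let $\Delta$ be its zero scheme. The set $B=\Delta(\R)\cap\R^s$ is open in $\Delta(\R)$ and compact, so we can extend $u$ to $\Delta(\R)$ by making it constant on the complement. Fix $\delta>0$, and let $\phi$ be as in Corollary~\ref{ExtensionCor}. The formula
\[\gamma_N(b)=\phi_b(\theta_N(b))\]
defines a continuous, conjugation-invariant section of $V\otimes L_N$, with norm bounded independently of $N$.

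\smallskip

We first find an approximate algebraic solution. Expanding $\phi_b$ in a basis of $H^0(L)$, we see that $\gamma_N$ is a sum of fixed continuous functions times bounded holomorphic sections of $L_N$. By Lemma~\ref{LattesLemma}(1), there are $g_N\in V\otimes H^0(L_N)$ with $\|g_N-\gamma_N\|\to0$. In the same way,
\[F_i(\gamma_N)=\sum_\sigma a_{i,\sigma}\,\theta_N^*\sigma,\]
where $\sigma$ runs through a basis of $H^0(L^{d_i})$ and $a_{i,\sigma}(b)$ is the coefficient of $\sigma$ in $F_i(\phi_b)$. These continuous functions vanish on $\Delta(\C)$. Each is therefore a uniform limit of functions vanishing near $\Delta(\C)$, and those have the form $p\alpha$ with $\alpha$ a continuous section of $\cA^{-1}$. Applying Lemma~\ref{LattesLemma}(1) to such $\alpha$, we find that the distance from $F_i(\gamma_N)$ to $p\,H^0(\cA^{-1}\otimes L_N^{d_i})$ tends to zero. So there are $y_N\in\bigoplus H^0(L_N^{d_i})$, divisible by $p$, with
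\begin{equation}
\label{Approx}
\|g_N-\gamma_N\|\to0,\qquad\|F(g_N)-y_N\|\to0.
\end{equation}
Averaging with complex conjugates, we may take $g_N$ and $y_N$ to be real.

\smallskip

Next we solve the linearized equation, uniformly in $N$. Since every $\phi_b$ is free, for each $i$ and each monomial $\tau\in H^0(L^{d_i-1})$ there is a continuous map $h_{i,\tau}\colon Z(\C)\to V$ such that $dF_{\phi_b}(h_{i,\tau}(b))$ has $\tau$ in place $i$ and zero elsewhere. Given $f=(f_i)\in\bigoplus H^0(L_N^{d_i})$, write $f_i=\sum_\tau(\theta_N^*\tau)f_{i,\tau}$ as in Lemma~\ref{LattesLemma}(2). The continuous section $\tilde h=\sum h_{i,\tau}f_{i,\tau}$ of $V\otimes L_N$ then satisfies $dF_{\gamma_N}(\tilde h)=f$ at every point. Applying Lemma~\ref{LattesLemma}(1) to the coordinates of the $h_{i,\tau}$, we obtain $h\in V\otimes H^0(L_N)$ with
\[\|h\|\le C\|f\|,\qquad\|dF_{\gamma_N}(h)-f\|\le\delta_N\|f\|.\]
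Here $C$ is independent of $N$ and $f$, and $\delta_N\to0$ independently of $f$. If $f$ is real, we may take $h$ to be real by averaging.

For $\|g-\gamma_N\|\le1$ and $\|f\|\le1$, Taylor's formula at each point gives
\[\|F(g+h)-F(g)-f\|\le C'\bigl(\delta_N+\|g-\gamma_N\|+\|f\|\bigr)\|f\|,\]
with $C'$ independent of $N$. So there is $\eta>0$ such that the right side is at most $\|f\|/2$ whenever $N$ is large, $\|g-\gamma_N\|\le\eta$ and $\|f\|\le\eta$.

\smallskip

Now start with $g=g_N$, and repeatedly replace $g$ by $g+h$, where $h$ is attached as above to $f=y_N-F(g)$. The error $\|f\|$ is at least halved at each step, so the total displacement is at most $2C\|F(g_N)-y_N\|$. By (\ref{Approx}), for large $N$ we never leave the range in which the estimate holds. The process converges in the finite-dimensional space $V\otimes H^0(L_N)$, and gives real sections $g_N'$ with
\[F(g'_N)=y_N,\qquad\|g_N'-\gamma_N\|\to0.\]

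The map $\theta_N$ preserves $Z(\R)$, on which the norm of $\rho$ is bounded below. So $u_N=g'_N/\theta_N^*\rho$ is a regular map $Z(\R)\to\R^{n+1}$, and it differs from $\gamma_N/\theta_N^*\rho$ by an amount which tends uniformly to zero. On $B$, the latter map is within $\delta$ of $u$ by Corollary~\ref{ExtensionCor}(3). Finally, $F(u_N)=0$ on $B$, because $p$ divides $y_N$. For small $\delta$ and large $N$, the values of $u_N$ on $B$ therefore lie in the open subset $Y^{ns}(\R)$ of $Y(\R)$, and they are within $2\delta$ of those of $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{RealThm} and Corollary~\ref{IntroCor}]
Recall that a smooth complete intersection has rank at least $n+2-k$. If $B$ has dimension at most $r$, a general real linear map to $\C^{2r+1}$ is finite and injective on the complex Zariski closure of $B$. The image is closed, and by injectivity its real points come from real points. So we get a polynomial homeomorphism from $B$ onto a compact real algebraic subset of $\R^{2r+1}$. Theorem~\ref{RealThm} follows from Theorem~\ref{MainTheorem} with $s=2r+1$.

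Under the hypothesis of the corollary, Theorem~\ref{MainTheorem} applies to all spheres of dimension at most $r+1$. Let $0\le j\le r$. If $Y^{ns}(\R)$ is $r$-connected, a regular map from $S^j$ extends to a continuous map from $S^{j+1}$, and this extension is a limit of regular maps. Conversely, suppose that $Y^{ns}(\R)$ is rationally $r$-connected. A continuous map from $S^j$ is a limit of regular maps, hence a limit of maps which extend over $S^{j+1}$ and so are null-homotopic. Any map sufficiently close to the given one is homotopic to it, so the given map is null-homotopic too.
\end{proof}

\end{document}
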